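\documentclass[11pt]{amsart}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Scalar curvature and finiteness]{\bf Sobolev inequalities, scalar curvature and topological finiteness of three manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed orientable three manifolds with bounded Sobolev constant, whose scalar curvature has negative part bounded in $L^{3/2}$, have only finitely many possible prime summands. With Ricci curvature in place of scalar curvature, there are finitely many diffeomorphism types. The exponent is the critical one, and nothing is assumed to be small. The result is quantitative: up to constant factors, the Matveev complexity of an aspherical three manifold equals an invariant defined by the conformal Laplacian.
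\end{abstract}

\maketitle

\section{Introduction}

Since Cheeger's finiteness theorem [Ch], a basic problem in Riemannian geometry has been to decide how little curvature control is enough to confine non-collapsed manifolds to finitely many topological types. When only integrals of curvature are bounded, non-collapsing is usually expressed by a Sobolev inequality. In dimension three its scale invariant form is
\begin{equation}\label{sob}
\Big(\int v^6\Big)^{1/3}\le A\int\big(|\nabla v|^2+\vol(M)^{-2/3}v^2\big),\qquad v\in W^{1,2}(M).
\end{equation}

A Sobolev inequality, volume bounds and an $L^p$ bound on the full curvature tensor give finiteness in dimension $n$ when $p>n/2$; see Yang [Ya] and Brooks, Perry and Petersen [BPP]. At the critical exponent $p=n/2$ curvature can concentrate. Anderson and Cheeger [AC] proved finiteness there under a pointwise two sided Ricci bound, and Jiang and Wei [JW] under a pointwise lower one. In dimension three, a pointwise lower Ricci bound, together with volume and diameter bounds, is enough. This is due to Zhu [Zhu] for homotopy types and to Simon [Si] for diffeomorphism types.

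Much less is known for scalar curvature. Lee, Naber and Neumayer [LNN] treat almost nonnegative scalar curvature and almost Euclidean entropy. In that regime the Ricci flow stays smooth for a definite time, so a volume bound gives finiteness. Perelman's work [P2], [KL] bounds the simplicial volume of a three manifold by $\int R_-^{3/2}$, but infinitely many prime manifolds satisfy any such bound.

These results leave two questions open. Does finiteness hold at the critical exponent with no pointwise curvature bound? Is there a finiteness theorem for scalar curvature when the Sobolev constant, or the entropy, is merely bounded? In this paper we answer both in dimension three. The main tool is an idea of Q. S. Zhang [Z]: the best log Sobolev constant survives any number of Ricci flow surgeries, because its minimizer decays along the horns where the surgeries are made.

We first fix some notation. Throughout, $M$ is a closed, connected, orientable three manifold. The scalar curvature is $R$ and $R_\pm=\max(\pm R,0)$. The negative part of the least Ricci eigenvalue is $Ric_-$. The letter $C$ stands for universal constants, and $C(A)$ for constants depending only on $A$. Both may change from line to line.

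\begin{definition}
The best log Sobolev constant with parameter $\tau>0$ is
$\mu(g,\tau)=\inf\{\mathcal W(g,v,\tau):\|v\|_2=1\}$, where
\[
\mathcal W(g,v,\tau)=\int\big[\tau(4|\nabla v|^2+Rv^2)-v^2\ln v^2\big]-\frac32\ln(4\pi\tau)-3
\]
is Perelman's entropy. On a disconnected manifold, $\mu$ equals the minimum of its values on the components.
\end{definition}

\begin{definition}
$\mathcal P(p)$ is the class of connected sums of copies of $S^2\times S^1$ and of spherical space forms $S^3/\Gamma$ with $|\Gamma|\le p$.
\end{definition}

We write $c(M)$ for the Matveev complexity [Ma, Chapter 2]. It is a nonnegative integer, it is additive under connected sums, and it is at most the number of tetrahedra in any triangulation. For irreducible $M$ other than $S^3$, $RP^3$ and $L(3,1)$, it is the least number of tetrahedra from which $M$ can be glued. Thus only finitely many prime manifolds have a given complexity.

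Our main result is the following.

\begin{theorem}\label{main}
Let $A\ge1$. Suppose that a metric $g$ and a continuous function $V\ge0$ on $M$ satisfy
\begin{equation}\label{hyp}
\Big(\int v^6\Big)^{1/3}\le A\int\big(8|\nabla v|^2+Rv^2+Vv^2\big),\qquad v\in W^{1,2}(M).
\end{equation}
Then $M$ is diffeomorphic to $M'\#P$, where
\[
c(M')\le C(A)\int V^{3/2},\qquad P\in\mathcal P(CA^{3/2}).
\]
Suppose instead that, for some $B\ge0$,
\begin{equation}\label{ent}
R\ge-1,\qquad \mu(g,\tau)\ge-B\quad\text{for }0<\tau\le2.
\end{equation}
Then the same holds with $c(M')\le C(B)\vol(M,g)$ and $P\in\mathcal P(Ce^B)$.
\end{theorem}

\begin{corollary}\label{fin}
Fix $A\ge1$ and $\Lambda\ge0$, and consider all $(M,g)$ satisfying \eqref{sob}.

(a). Those with $\int R_-^{3/2}\le\Lambda$ have their prime summands in a finite list depending only on $A$ and $\Lambda$. The complexities of the aspherical summands of $M$ add up to at most $C(A)(1+\Lambda)$.

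(b). Those with $\int Ric_-^{3/2}\le\Lambda$ fall into finitely many diffeomorphism types.
\end{corollary}

The complexity bound has the right order for every aspherical manifold.

\begin{corollary}\label{two}
Let $I_A(M)$ be the infimum of $\int V^{3/2}$ over all pairs $(g,V)$ satisfying \eqref{hyp}. There is a universal $A_0$ such that, for $A\ge A_0$ and all aspherical $M$,
\[
C(A)^{-1}c(M)\le I_A(M)\le C\,c(M).
\]
\end{corollary}

\begin{remark}
The Sobolev hypothesis cannot be dropped, since infinitely many closed hyperbolic manifolds have volume below a fixed bound. Nor can the summand $P$. By Kobayashi's connected sum inequality [Ko], every member of $\mathcal P(p)$ has a metric satisfying \eqref{hyp} with $V=0$ and $A=Cp^{2/3}$.

When $V=0$ and $M$ is itself a space form, the sharp bound on $|\Gamma|$ is Schoen's conjecture on Yamabe invariants. Proofs by Poincar\'e--Einstein fillings have recently appeared in [MWYZ], for lens spaces, and in [Lo]. We claim nothing new in that case. Our constant $C(A)$ comes from a compactness argument and is not explicit.
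\end{remark}

\begin{remark}
Theorem \ref{main} fails if the coefficient $8$ is replaced by any $a>8$. On an arbitrary $M$, scale a metric $g$ up until $R\ge-1$ and $\|f\|_6^2\le C\int(|\nabla f|^2+f^2)$ for all $f$. Let $\psi$ be a Morse function, $\hat g=e^{4k\psi}g$ and $f=e^{k\psi}v$. Then
\[
\begin{aligned}
\int(a|\nabla v|^2+\hat Rv^2)\,d\mu_{\hat g}
&=\int\big(8|\nabla f|^2+Rf^2+(a-8)|\nabla f-kf\nabla\psi|^2\big)d\mu_g\\
&\ge\int\Big(4|\nabla f|^2-f^2+\frac{4(a-8)}{a-4}k^2|\nabla\psi|^2f^2\Big)d\mu_g.
\end{aligned}
\]
Since $\nabla\psi$ has finitely many zeros, this exceeds $\int(|\nabla f|^2+f^2)d\mu_g$ once $k$ is large. So every $M$ satisfies the modified inequality with $V=0$ and a universal $A$.
\end{remark}

We end with an outline of the proof. A conformal change turns the critical hypothesis \eqref{hyp} into \eqref{ent}, with volume at most a multiple of $\int V^{3/2}$. We run the Ricci flow with surgery from the new metric for one unit of time. The initial curvature is uncontrolled, so surgeries may start arbitrarily early. The constants in Perelman's construction are uncontrolled too, and so are those of [Z, Theorem 1.1], which concerns normalized initial data. However, Zhang's weighted estimate can be arranged so that the total loss of entropy is at most $1$. The resulting non-collapsing constant depends only on $B$. A blow-up argument then shows that the same is true of the canonical neighborhood scale at time $1$. Cutting that time slice along necks leaves pieces of bounded geometry and pieces of standard topology.

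\section{Proof of Theorem 1.1}

The facts we quote on Ricci flow with surgery are listed as (A1)--(A7) in the appendix. There we also define the $\delta$ flow $(M_t,g(t))$, $0\le t\le1$, of a metric $g$, its good points, and the numbers $r,\kappa_0,\rho,h$. The numbers $r$ and $\kappa_0$ depend on $g$ but not on $\delta$.

We begin with three lemmas. The first solves a Yamabe equation for a modified scalar curvature, a device familiar from [GL].

\begin{lemma}\label{conf}
Suppose \eqref{hyp} holds with $V$ smooth and positive. Then some metric $\hat g$ conformal to $g$ satisfies \eqref{ent} with $B=5+\frac32\ln(8\pi A)$, and $\vol(M,\hat g)\le3\int V^{3/2}d\mu_g$.
\end{lemma}

\begin{proof}
Let $\mathcal L=-8\Delta+R-V$. We claim that there is a smooth $\phi>0$ with
\[
\mathcal L\phi\ge-\phi^5,\qquad \int\phi^6\le3\int V^{3/2}.
\]
If the first eigenvalue of $\mathcal L$ is nonnegative, take a small multiple of the first eigenfunction. If it is negative, such a multiple is a subsolution of $\mathcal L\phi+\phi^5=0$ and a large constant is a supersolution. So there is a positive solution. By \eqref{hyp},
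\[
\int\phi^6=-\int\phi\mathcal L\phi\le2\int V\phi^2\le2\Big(\int V^{3/2}\Big)^{2/3}\Big(\int\phi^6\Big)^{1/3},
\]
which proves the claim.

Put $\hat g=\phi^4g$ and $\hat V=\phi^{-4}V$. Then $\hat R\ge\hat V-1\ge-1$. Applying \eqref{hyp} to $\phi v$ shows that $(\hat g,\hat V)$ also satisfies \eqref{hyp}. From now on we compute with $\hat g$. Let $\|v\|_2=1$ and $F=\int(4|\nabla v|^2+\hat Rv^2)$. Since $\hat V\le\hat R+1$, we get $\|v\|_6^2\le2A(F+1)$. Jensen's inequality and $\frac32\ln y\le y$ give
\[
\int v^2\ln v^2\le\frac32\ln\|v\|_6^2\le\frac32\ln\frac{2A}{\tau}+\tau(F+1).
\]
Hence $\mathcal W(\hat g,v,\tau)\ge-\tau-3-\frac32\ln(8\pi A)$.
\end{proof}

The next two lemmas adapt the method of [Z], which in turn builds on the eigenvalue estimates at the end of [P2] and [KL]. Fix a metric $g$ with $R\ge-1$ and a number $\tau_1\in(0,r^2]$. Let $T$ be a surgery time of the $\delta$ flow, and let $N$ be a component of $M_T$ containing a new cap. Let $\tau\in[\tau_1,2]$, and suppose that $\mu=\mu(g(T)|_N,\tau)\le0$. By [Ro] there is a smooth minimizer $u>0$ on $N$ with $\|u\|_2=1$. It solves
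\begin{equation}\label{EL}
\tau(-4\Delta u+Ru)=u\ln u^2+\Big(\mu+\frac32\ln(4\pi\tau)+3\Big)u.
\end{equation}

\begin{lemma}\label{sup}
There is a constant $E=E(\tau_1,\kappa_0)$ such that $-4\Delta u+Ru\le Eu$.
\end{lemma}

\begin{proof}
Let $m=u(x_0)$ be the maximum of $u$, and define $\ell\le r$ by
\[
\ell^{-2}=(8+\ln_+m^2)/\tau_1.
\]
By \eqref{EL}, $-4\Delta u+Ru\le\ell^{-2}u$. In particular $R(x_0)\le\ell^{-2}$, and $\Delta u\ge-\ell^{-2}u$ on $N$.

By (A2), the function $\max(R,r^{-2})^{-1/2}$ has a universal Lipschitz constant. So (A1) gives $|Rm|\le C\ell^{-2}$ on $B(x_0,\ell/C)$. The mean value inequality under a local Ricci bound (see [SC]) and (A3) now yield
\[
m^2\le\frac{C}{\vol B(x_0,\ell/C)}\le C\kappa_0^{-1}\tau_1^{-3/2}(8+\ln_+m^2)^{3/2}.
\]
This bounds $m$, and therefore $\ell^{-2}$.
\end{proof}

\begin{lemma}\label{agmon}
If $\delta$ is small, depending only on $r,\kappa_0,\tau_1$, then there is a smooth $v$ on $N$, supported away from the new caps, with $\|v\|_2=1$ and
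\[
\mathcal W(g(T),v,\tau)\le\mu+\delta h^3.
\]
\end{lemma}

\begin{proof}
Let $U$ be the union of the new caps in $N$ and of collars of length $h$ next to them. On the retained parts of the horns put
\[
\psi=\big(\min(R,h^{-2}/2)^4-\rho^{-8}\big)_+ .
\]
By (A4), $\psi$ vanishes on the boundary spheres of the horns, and on the collars it equals a constant larger than $h^{-8}/32$. Extend it by that constant over the caps and by zero elsewhere. The result is Lipschitz.

Almost everywhere, $\nabla\psi$ vanishes except at points of the horns where $\rho^{-2}<R<h^{-2}/2$. At those points $|\nabla R|\le R^{3/2}/100$, so $4|\nabla\psi|^2\le R^9/128$. If in addition $R\ge2\rho^{-2}$, then $\psi\ge R^4/2$. It follows that
\begin{equation}\label{weight}
4|\nabla\psi|^2\le\tfrac14R\psi^2+4\rho^{-18}\qquad\text{on }N.
\end{equation}
Multiplying the inequality of Lemma \ref{sup} by $\psi^2u$ and integrating, we get
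\[
\int4|\nabla(\psi u)|^2+\int(R-E)\psi^2u^2\le4\int|\nabla\psi|^2u^2 .
\]
For small $\delta$ we have $R\ge\rho^{-2}\ge2E$ on the support of $\psi$. So \eqref{weight} gives $\int R\psi^2u^2\le16\rho^{-18}$. On $U$ we have $R\psi^2\ge h^{-18}/C$. Using (A4) again,
\begin{equation}\label{decay}
\int_Uu^2\le C(h/\rho)^{18}\le C(h/r)^9.
\end{equation}

Choose $0\le\chi\le1$ with $\chi=0$ near the caps, $\chi=1$ outside $U$ and $|\nabla\chi|\le C/h$. Then $\beta=\int\chi^2u^2\in[1/2,1]$ for small $\delta$. Let $v=\chi u/\sqrt\beta$. Testing \eqref{EL} with $\chi^2u$, as in [Z, Lemma 2.3], and using \eqref{decay}, we find
\[
\mathcal W(g(T),v,\tau)=\mu+\ln\beta+\frac1\beta\int\big(4\tau|\nabla\chi|^2-\chi^2\ln\chi^2\big)u^2\le\mu+Cr^{-9}h^7 .
\]
Since $h\le\delta^2$, the last term is at most $\delta h^3$ for small $\delta$.
\end{proof}

\noindent{\bf Proof of Theorem 1.1.}
There are five steps. In the first four, $g$ satisfies \eqref{ent}.

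\medskip
{\bf Step 1. The surgeries lower the log Sobolev constant by at most $1$ in total.}
\medskip

Fix $\tau_1\in(0,r^2]$. We show that if $\delta$ is small, depending on $g$ and $\tau_1$, then
\begin{equation}\label{unif}
\mu(g(t_0),\tau)\ge-B-1,\qquad 0\le t_0\le1,\quad \tau_1\le\tau\le1 .
\end{equation}

For $t\le t_0$ let $f(t)=\min\{0,\mu(g(t),\tau+t_0-t)\}$. The parameter stays in $[\tau_1,2]$, and $f(0)\ge-B$. Between surgeries $f$ is nondecreasing, by [P1, \S3].

Let $T$ be a surgery time with $f(T)<0$, and let $N$ be a component of $M_T$ realizing $f(T)$. If $N$ has no new cap, let $v$ be the minimizer on $N$. Otherwise take $v$ from Lemma \ref{agmon}. On the support of $v$ the metrics $g(t)$ converge smoothly to $g(T)$ as $t\uparrow T$, so $v$ can be used, after normalization, as a test function just before $T$. Hence $f$ does not drop at $T$ in the first case, and it drops by at most $\delta h^3$ in the second.

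Since $R\ge-1$, the function $e^{-t}\vol(M_t)$ is nonincreasing. Each cut removes volume at least $h^3$. So the sum of $h^3$ over all cuts is at most $e\vol(M,g)$. Taking $\delta\le(e\vol(M,g))^{-1}$ proves \eqref{unif}.

\medskip
{\bf Step 2. Non-collapsing, and a bound for the round components.}
\medskip

Suppose $\tau_1\le s^2\le1$ and $|Rm|\le s^{-2}$ on $B(x,t,s)$. Let $v$ be a normalized cut-off function supported in this ball and constant on $B(x,t,s/2)$. Volume comparison gives $s^2\int(4|\nabla v|^2+Rv^2)\le C$. Jensen's inequality gives $-\int v^2\ln v^2\le\ln\vol B(x,t,s)$. So \eqref{unif} with $\tau=s^2$ implies
\begin{equation}\label{nc}
\vol B(x,t,s)\ge\kappa s^3,\qquad \kappa=e^{-B}/C .
\end{equation}

Next let $X$ be an $\epsilon$ round component of some $M_t$, with $R\ge1$ on $X$. We claim that
\begin{equation}\label{order}
|\pi_1(X)|\le Ce^B .
\end{equation}
We may assume $|\pi_1(X)|>2$. If $\min_XR\le r^{-2}$, put $\tau=1/\min_XR\in[\tau_1,1]$. Then $\vol(X)\le C\tau^{3/2}/|\pi_1(X)|$. Testing \eqref{unif} with a constant function on $X$ gives $\vol(X)\ge e^{-B}\tau^{3/2}/C$, and \eqref{order} follows.

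Otherwise follow $X$ backward in time. As long as $\min_XR\ge r^{-2}$, all its points are good. By (A7)(ii) and the order of its fundamental group, $X$ is then $\epsilon$ round. So it contains no new cap, and it persists as a component at slightly earlier times. Since $R<r^{-2}$ at time $0$, we reach a time when $X$ is $\epsilon$ round and $\min_XR=r^{-2}$. The first case applies there.

\medskip
{\bf Step 3. The canonical neighborhood scale depends only on $B$.}
\medskip

We claim that there is $K=K(B)\ge1$ with the following property. For every $g$ satisfying \eqref{ent}, and all $\delta$ small enough depending on $g$,
\begin{equation}\label{good}
\text{every point with } tR(x,t)\ge K\text{ is good.}
\end{equation}
The argument follows the plan of [P1, 12.1].

If the claim fails, then for each $k$ there is a metric $g_k$ satisfying \eqref{ent} which has $\delta$ flows, with $\delta$ arbitrarily small, containing a point that is not good and where $tR\ge k$. Let $r_k$ be the number $r$ of $g_k$. Choose such a flow with $\delta_k\le r_k/k$, and with $\delta_k$ so small that Steps 1 and 2 apply with $\tau_1=r_k^2/k$ and (A6) applies for $L=1,\dots,k$.

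Points that are not good have $R<r_k^{-2}$. So we can pick one, $(x_k,t_k)$, at which $tR$ is at least half of its supremum over all such points. Put $Q_k=R(x_k,t_k)$. Then $t_kQ_k\to\infty$ and $Q_k<r_k^{-2}$. Rescale parabolically by $Q_k$ and move $t_k$ to $0$. On $[-t_kQ_k/2,0]$ the rescaled flows have these properties.

\begin{enumerate}
\item[(i)] Points with $R>4$ are good, by the choice of $(x_k,t_k)$.
\item[(ii)] For each $\eta>0$, the sectional curvatures are at least $-\eta R_+-o(1)$, by (A1).
\item[(iii)] For each fixed scale $s$, \eqref{nc} holds when $k$ is large.
\item[(iv)] On new caps $R\ge r_k^2\delta_k^{-4}/C$, which tends to infinity.
\end{enumerate}

Let $a\ge4$ and $D>0$. Suppose $R(y,t)\le a$, with $t\le0$ in a fixed bounded interval and $k$ large. Integrate the derivative estimates of (A2) in space and backward in time, using (i). By (iv) no new cap is met. With (ii), we obtain $s=s(a)>0$ such that
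\begin{equation}\label{back}
B(y,t,s)\times[t-s^2,t]\text{ is unscathed and }|Rm|\le s^{-2}/3\text{ on it.}
\end{equation}
By (iii) we may apply (A6) with an integer $L\ge\max(D/s,1/\kappa)$. Its restriction on the radius holds because $t_kQ_k\to\infty$. Hence
\begin{equation}\label{dist}
R\le b(a,D,\kappa)\quad\text{on }B(y,t,D).
\end{equation}

By \eqref{back}, \eqref{dist}, (iii) and Shi's estimates, a subsequence of the time $0$ slices, based at $x_k$, converges smoothly to a complete manifold $M_\infty$. It has nonnegative sectional curvature, and $R=1$ at the base point. Its curvature is bounded. Indeed, otherwise $M_\infty$ is noncompact, and by (i) it contains $2\epsilon$ necks of arbitrarily small radius, contrary to (A7)(i). Let $a_0$ be the supremum of its scalar curvature. By (iii), its unit balls have volume at least some $v_0>0$. By \eqref{back}, the convergence extends to a short backward time interval, with bounded curvature.

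Suppose that a subsequence converges on $[-S,0]$ to a complete flow of bounded curvature. The curvature is nonnegative by (ii). We bound it in terms of $S,a_0,v_0,\kappa$ alone. Hamilton's Harnack inequality gives $R(\cdot,t)\le a_0S/(S+t)$. By [P1, Lemma 8.3(b)], distances decrease at a rate of at most $C(\sup R(\cdot,t))^{1/2}$. Integrating in time,
\[
B(y,0,1)\subset B(y,t,D),\qquad D=1+CS\sqrt{a_0},
\]
for all $y$ and all $t\in[-S,0]$. The volume element decreases in time, so $B(y,t,D)$ has volume at least $v_0$ at time $t$. By Petrunin's theorem [Pe], the integral of $R$ over a ball of radius $D$ in a complete three manifold of nonnegative sectional curvature is at most $CD$. Thus some point of $B(y,t,D)$ has $R\le CD/v_0$. Passing \eqref{dist} to the limit, we get
\[
R(y,t)\le b(CD/v_0+4,D+1,\kappa).
\]

This bound and \eqref{back} extend the convergence, along a further subsequence, beyond $-S$ and again with bounded curvature. The length of the extension is bounded below as long as $S$ is bounded. Repeating and taking a diagonal subsequence, we obtain an ancient limit. It is complete and nonflat, has nonnegative curvature which is bounded on compact time intervals, and is non-collapsed at all scales. So it is a $\kappa$ solution. By (A2), $(x_k,t_k)$ is good for large $k$. This contradiction proves \eqref{good}.

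\medskip
{\bf Step 4. We cut the time one slice along necks.}
\medskip

Let $C_1\ge10$ be the constant in (A2), and put $K'=C_1^4K$. By (A1), there is $s_0=s_0(B)\le(K')^{-1/2}$ such that $|Rm|\le s_0^{-2}$ wherever $R\le K'$ in $M_1$. Fix a $\delta$ flow for which \eqref{good} holds and Steps 1 and 2 apply with $\tau_1=\min(r^2,s_0^2)$. Recall that $\vol(M_1)\le e\vol(M,g)$.

Let $Z\subset M_1$ be the set of centers $z$ of $\sqrt\epsilon$ necks with $K\le R(z)\le K'$. Choose a maximal family $z_i\in Z$ such that the balls $B(z_i,20R(z_i)^{-1/2})$ are disjoint. Each ball has volume at least $1/C(B)$, so there are at most $C(B)\vol(M_1)$ of them. Let $\Sigma_i$ be the central sphere of the neck at $z_i$. We call the components of $M_1-\bigcup\Sigma_i$ pieces.

\emph{No piece contains both a point with $R<K$ and a point with $R>K'$.} Otherwise, join two such points by a path $\gamma$ in the piece. It passes through a point $y$ with $R(y)=C_1^2K$. On the canonical neighborhood of $y$ we have $C_1K\le R\le C_1^3K$, so $\gamma$ leaves this neighborhood. The neighborhood is therefore a neck or a cap, and $\gamma$ crosses at least one half of an $\epsilon$ neck in it. A point $z$ in the middle of that half belongs to $Z$, and $\gamma$ crosses the $\sqrt\epsilon$ neck at $z$ from end to end. By maximality, $B(z,20R(z)^{-1/2})$ meets one of the chosen balls. By (A7)(iii), the corresponding $\Sigma_i$ separates the ends of the neck at $z$. So $\gamma$ meets $\Sigma_i$, a contradiction.

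Call a piece thick if $R\le K'$ on it, and thin otherwise. Close up each piece by attaching a ball to each boundary sphere.

A thin piece has $R\ge K$, so all its points are good and (A7)(ii) applies. If it lies in an $\epsilon$ round component, it is that whole component, since such a component contains no neck. Then \eqref{order} applies. Otherwise it embeds in $S^3$, $RP^3$, $RP^3\#RP^3$ or $S^2\times S^1$, and after closing up it is a connected summand of that manifold. In both cases we get a member of $\mathcal P(Ce^B)$.

A thick piece has disjoint, almost cylindrical boundary collars, with radii between $(K')^{-1/2}$ and $K^{-1/2}$. Interpolate to the exact cylinder in each collar, and attach a rescaled copy of one fixed smooth cap. The closed manifolds so obtained have $|Rm|\le C(B)$ and total volume at most $C(B)\vol(M_1)$. Their balls of radius $s_0$ have volume at least $1/C(B)$. This is clear in the caps and collars, and follows from \eqref{nc} elsewhere. By [CGT], their injectivity radii are at least $1/C(B)$.

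A closed manifold with these bounds on curvature and injectivity radius has a triangulation with at most $C(B)$ tetrahedra per unit volume; see for instance [BDG]. So the complexities of the closed up thick pieces add up to at most $C(B)\vol(M,g)$.

\medskip
{\bf Step 5. Conclusion.}
\medskip

Each component of $M_1$ is a connected sum of closed up pieces and copies of $S^2\times S^1$. By (A5) and \eqref{order}, $M$ is a connected sum of the components of $M_1$ and of a member of $\mathcal P(Ce^B)$. Let $M'$ be the connected sum of the closed up thick pieces, or $S^3$ if there are none. By Step 4 and additivity of complexity, $M=M'\#P$ with $P\in\mathcal P(Ce^B)$ and $c(M')\le C(B)\vol(M,g)$. This is the second assertion of the theorem.

Now assume \eqref{hyp}. It remains true for any smooth $\tilde V>V$. Lemma \ref{conf} and the second assertion give $M=M'\#P$ with $P\in\mathcal P(CA^{3/2})$ and $c(M')\le C(A)\int\tilde V^{3/2}$. Since complexity is an integer, taking $\tilde V$ close enough to $V$ gives the first assertion. \qed

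\section{Proof of the corollaries}

\noindent{\bf Proof of Corollary \ref{fin}.}
Scale so that $\vol(M)=1$.

(a). Inequality \eqref{sob} implies \eqref{hyp} with $V=R_-+1$, and $\int V^{3/2}\le\sqrt2(\Lambda+1)$. There are finitely many prime manifolds of bounded complexity, and finitely many space forms with fundamental group of bounded order. Every aspherical summand of $M$ is a summand of $M'$. So (a) follows from Theorem \ref{main}.

(b). Since $R_-\le3Ric_-$, part (a) applies. It remains to bound the number $k$ of nontrivial prime summands. We do this by estimating the first Betti number of a finite cover from both sides.

Write $\pi_1(M)=G_1*\dots*G_k$. By geometrization and [Hem], each $G_i$ has a nontrivial finite quotient $F_i$. Let $X$ be the cover, of degree $d$, defined by the kernel of $\pi_1(M)\to\prod F_i$. The lifts of the decomposing spheres give a dual graph with $kd$ edges and $d+\sum d/|F_i|$ vertices, and $\pi_1(X)$ maps onto its fundamental group. Hence
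\begin{equation}\label{low}
b_1(X)\ge d(k/2-1).
\end{equation}

For $v$ on $X$, apply \eqref{sob} to $(\sum v^2)^{1/2}$, the sum being taken over the fibers. This gives $\|v\|_6^2\le A\int_X(|\nabla v|^2+v^2)$. We now use the argument of Li and Yau [LY], as applied to Betti numbers in [BB].

Choose a smooth $q\ge Ric_-+1$ on $X$ with $J=\int_Xq^{3/2}\le2d(\Lambda+1)$, and let $dm=q\,d\mu_g$. By Bochner's formula, the operator $q^{-1}(\nabla^*\nabla+1)$ on one forms in $L^2(m)$ has at least $b_1(X)$ eigenvalues in $[0,1]$. Let $H$ be the heat kernel, with respect to $m$, of the scalar operator $q^{-1}(-\Delta+1)$. Put $\Theta(t)=\iint H(x,y,t)^2dm\,dm$. Kato's inequality gives $b_1(X)\le3e^2\Theta(1)$.

Set
\[
Y(t)=\int\|H(x,\cdot,t)\|_{L^6(\mu_g)}^2dm(x),\qquad w(x,t)=\int H(x,y,t)q^{1/4}(y)\,dm(y).
\]
The Sobolev inequality gives $\Theta'\le-2Y/A$. The semigroup contracts $L^2(m)$, so $\int w^2dm\le J$. Using H\"older's inequality twice,
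\[
\Theta\le\int\|H(x,\cdot,t)\|_{L^6(\mu_g)}^{6/5}\,w^{4/5}\,dm(x)\le Y^{3/5}J^{2/5}.
\]
Thus $(\Theta^{-2/3})'\ge\frac{4}{3A}J^{-2/3}$, and so $\Theta(1)\le A^{3/2}J$. Comparing with \eqref{low}, we conclude that $k\le2+CA^{3/2}(\Lambda+1)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{two}.}
An aspherical $M$ is irreducible and belongs to no class $\mathcal P(p)$. So $M'=M$ in Theorem \ref{main}, which gives the lower bound.

For the upper bound it suffices to find a metric of volume at most $Cc(M)$ with universal bounds on curvature and injectivity radius. Such a metric satisfies \eqref{hyp} with universal constants $A_0$ and $V$; see [Heb]. The construction is probably known to experts, and we include it for completeness. Below, bounded geometry includes universal bounds on the derivatives of curvature.

After subdivision, $M$ has a simplicial triangulation with $n\le Cc(M)$ tetrahedra. Truncate the vertices and edges of a model tetrahedron, so that each edge is replaced by a square. Give this polytope a fixed metric which has the symmetries of the tetrahedron, is a product near its faces, and makes the squares flat unit squares. Glue $n$ copies according to the triangulation.

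Around an edge of valence $l$, the squares form an annulus $S^1(l)\times[0,1]$. Attach $D_l\times[0,1]$ to it, where $D_l$ is a disc of bounded geometry and area at most $Cl$, with a product collar and boundary length $l$. A hyperbolic disc, modified near its boundary, will do. The valences add up to $6n$. So we have a metric of bounded geometry on the complement of balls about the vertices. It is a product near the boundary, and its volume and boundary area are at most $Cn$.

It remains to fill in each boundary sphere $(\Sigma,\gamma)$. Choose three points on it whose mutual distances have a universal lower bound. Map $\Sigma$ conformally onto the unit sphere, sending these points to $0,1,\infty$, and write the round metric as $g_0=e^{-2w}\gamma$. Every disc of a small universal radius misses two of the three points. So, up to one of finitely many M\"obius maps, the uniformizing map is given in uniform isothermal coordinates by a univalent function $f$ omitting $0$ and $\infty$. Koebe's theorems give $|f'|\le C|f|$ and $|f^{(j)}|\le C_j|f'|$ at the center. It follows that $w\ge-C$ and $|\nabla^jw|_\gamma\le C_j$ for $j\ge1$.

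Add a universal constant to $w$ to get $\bar w\ge2$. Consider the ball $\{\varrho\le\bar w\}$ in hyperbolic space, with metric $d\varrho^2+\sinh^2\!\varrho\,g_0$. Its volume is at most $C\int e^{2w}d\mu_{g_0}=C\,\mathrm{area}(\Sigma,\gamma)$. In the collar coordinate $s=\bar w-\varrho\in[0,1]$, its metric is
\[
(dw-ds)^2+\sinh^2(\bar w-s)e^{-2w}\gamma .
\]
This is uniformly equivalent to $ds^2+\gamma$, with bounded derivatives. Interpolate between the two metrics and glue in the ball. The resulting metric on $M$ has bounded geometry and volume at most $Cn$. \qed

\section{Appendix}

Here we state the results on Ricci flow with surgery that were used above. They come from [P2], with detailed proofs in [KL], [CZ] and [MT].

An $\epsilon$ neck centered at $x$ is a region which, after scaling by $R(x)$, is $\epsilon$ close in $C^{[1/\epsilon]}$ to the round $S^2\times(-1/\epsilon,1/\epsilon)$ of scalar curvature one. Its radius is $R(x)^{-1/2}$. An $\epsilon$ cap is an open ball or a punctured $RP^3$ whose end is an $\epsilon$ neck, and the rest of it is its core. A component is $\epsilon$ round if, after scaling, it is $\epsilon$ close to a spherical space form. We fix a universal $\epsilon$ so small that the statements below hold and $|\nabla R|\le R^{3/2}/100$ on every $\epsilon$ neck.

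Given $(M,g)$, choose $\lambda\ge1$ so that $\lambda g$ is normalized in Perelman's sense. For every small constant $\delta$, the flow with $(r(\cdot),\delta)$ cutoff starting from $\lambda g$ exists on $[0,\lambda]$ and has finitely many surgeries ([P2, 5.1], [KL, \S77]). We scale it back to $[0,1]$ and call it a \emph{$\delta$ flow} of $g$. At a surgery time, $M_t$ denotes the manifold after surgery. It may be disconnected or empty. There are $r,\kappa_0\in(0,1)$, depending on $\lambda$ only, such that $R<r^{-2}$ at time $0$ and the following hold for all small $\delta$.

\medskip
\noindent{\bf (A1) Pinching.} The minimum of $R$ is nondecreasing, and $|Rm|\le C\max(R,r^{-2})$. For each $\eta>0$, the sectional curvatures are at least $-\eta R_+-C(\eta)/t$. This is the scale invariant form of the Hamilton--Ivey estimate.

\medskip
\noindent{\bf (A2) Canonical neighborhoods} ([P2, 1.5, 4.1], [MT, Chapter 9]). A point $(x,t)$ is \emph{good} if it has a canonical neighborhood. Every point with $R\ge r^{-2}$ is good. If the parabolic rescalings about a sequence of points, by their scalar curvatures, converge smoothly to a $\kappa$ solution, then these points are eventually good.

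At a good point, $R>0$, $|\nabla R|\le C_1R^{3/2}$ and $|\partial_tR|\le C_1R^2$, where $C_1\ge10$ is universal. The neighborhood has diameter at most $C_1R(x,t)^{-1/2}$, and its scalar curvature is within a factor $C_1$ of $R(x,t)$. It is an $\epsilon$ neck centered at $x$, an $\epsilon$ cap with $x$ in its core, a component diffeomorphic to $S^3$ or $RP^3$, or an $\epsilon$ round component.

\medskip
\noindent{\bf (A3) Volume of small balls.} If $x$ lies in a component of $M_T$ containing a new cap, then $\vol B(x,T,s)\ge\kappa_0s^3$ for $s\le\max(R(x,T),r^{-2})^{-1/2}$. Where $R\ge r^{-2}$, this follows from the volume bound in the definition of a canonical neighborhood. Elsewhere it is Perelman's non-collapsing, which applies because (A2) gives an unscathed parabolic neighborhood of size $r/C$.

\medskip
\noindent{\bf (A4) Surgery} ([P2, 4.3, 4.4], [KL, \S\S71--73]). To a surgery time $T$ belong the numbers $\rho=\delta r(T)$ and $h\le\delta\rho$, where $r\le r(T)\le1$. Thus
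\[
\rho\le\delta,\qquad h\le\delta^2,\qquad (h/\rho)^2\le h/r .
\]
The cuts are made in disjoint $\epsilon$ horns, whose boundary spheres lie in $\{R\le\rho^{-2}\}$. Every point of a horn lies in an $\epsilon$ neck. Each horn is cut in a $\delta$ neck of radius $h$, and its tip is replaced by a \emph{new cap}, in which we include the whole region where the metric is altered. On a new cap $R\ge h^{-2}/C$. Away from the new caps, $g(T)$ is the smooth limit of $g(t)$ as $t\uparrow T$. Each cut lowers the volume by at least $h^3$.

\medskip
\noindent{\bf (A5) Topology} ([P2, \S3], [KL, \S\S67, 73]). $M$ is a connected sum of the components of $M_1$, copies of $S^2\times S^1$ and $RP^3$, and discarded components which, just before their removal, were $\epsilon$ round with $R\ge r^{-2}$.

\medskip
\noindent{\bf (A6) Bounded curvature at bounded distance} ([P2, 6.3(c)], [KL, \S84]). For each $L\ge1$ there are constants $K_L$ and $\bar r_L\in(0,1/2)$, depending only on $L$, such that the following holds when $\delta$ is small depending on $L$ and $\lambda$. Suppose $s\le\bar r_L\sqrt t$, the set $B(x,t,s)\times[t-s^2,t]$ is unscathed with $|Rm|\le s^{-2}/3$, and $\vol B(x,t,s)\ge s^3/L$. Then $R\le K_Ls^{-2}$ on $B(x,t,Ls)$.

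\medskip
\noindent{\bf (A7) Geometry of necks} ([CZ, \S6.1], [MT, Chapter 2 and Appendix]).

(i). A complete noncompact three manifold of nonnegative sectional curvature does not contain $2\epsilon$ necks of arbitrarily small radius.

(ii). A connected set of good points of $M_t$ lies in an $\epsilon$ round component, or in an open set diffeomorphic to $S^2\times\mathbf R$, $\mathbf R^3$, a punctured $RP^3$, $S^3$, $RP^3$, $RP^3\#RP^3$ or $S^2\times S^1$.

(iii). Let $z,z'$ be centers of $\sqrt\epsilon$ necks with $d(z,z')\le20(R(z)^{-1/2}+R(z')^{-1/2})$. Then the central sphere of each neck lies in the other neck and separates its ends.

\end{document}
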